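\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Hm}{\mathcal{H}_{\mathrm{mat}}}
\newcommand{\Ht}{\mathcal{H}_{\mathrm{tr}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[On the possible distributions of a commutator]{On the possible distributions of the commutator of two random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

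\begin{document}

\begin{abstract}
Let $a,b$ be self-adjoint elements of a tracial von Neumann algebra. If they are free, their distributions determine those of the commutator $i(ab-ba)$ and the anti-commutator $ab+ba$. We drop freeness and ask which distributions can occur. For the sum $a+b$ the answer is given by the Horn inequalities, and it is the same for large matrices as for arbitrary tracial algebras. We prove that both statements fail for the commutator. No recursively enumerable family of effective inequalities describes the limiting eigenvalue distributions of $A$, $B$ and $i(AB-BA)$. Moreover, there are $a,b$ in a $\mathrm{II}_1$ factor such that the distributions of $a$, $b$ and $i(ab-ba)$ cannot be simultaneously approximated by matrices. The proof encodes an arbitrary system of partitions of unity into these three measures and then applies $\mathrm{MIP}^*=\mathrm{RE}$.
\end{abstract}

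\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem of the range of the commutator}

How much do the distributions of two self-adjoint variables $a,b$ say about a polynomial in $a$ and $b$? For free variables they say everything. After the sum and the product, the first cases to be worked out were the commutator $i[a,b]=i(ab-ba)$, by Nica and Speicher \cite{NS}, and the anti-commutator $ab+ba$, by Fevrier, Mastnak, Nica and Szpojankowski \cite{FMNS} and by Perales \cite{Per}.

Freeness is only one of the possible relative positions of $a$ and $b$, and one would like to know the whole range of distributions as the position varies. For the sum of two Hermitian matrices this is Horn's problem \cite{Horn}. Its solution, due to Klyachko \cite{Kly} and Knutson and Tao \cite{KT}, is a recursively generated list of inequalities. Bercovici and Li \cite{BL} carried the list over to Connes embeddable factors; see \cite{JM} for a recent study of the limiting system. Bercovici, Collins, Dykema, Li and Timotin \cite{BCDLT} then proved that the inequalities hold in every finite factor. Hence the distributions of $a$, $b$ and $a+b$ never distinguish a tracial algebra from matrices.

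For the commutator only partial information has been available. When one matrix is a projection, the question concerns the singular values of an off-diagonal block, for which inequalities of Horn type are known \cite{FFLP}. For general pairs there are majorization bounds in terms of spectral spreads \cite{MSZ,ZS}.

The work closest to ours is that of Collins and Dykema \cite{CD}. They showed that Connes' embedding problem is equivalent to a version of Horn's problem for $x_1\otimes a+x_2\otimes b$, where $x_1,x_2$ run over Hermitian matrices of all sizes. The embedding problem was answered negatively by the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP}. From that theorem Goldbring and Hart \cite{GH} deduced that the set of mixed moments of tuples of matrices is not computable; see \cite{MSZh} for related undecidability results. In these statements the complexity is carried by matrix coefficients of unbounded size, or by mixed moments of many variables.

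\subsection{There are no Horn inequalities for the commutator}

In this paper we show that the same complexity is already present in one quadratic polynomial in two variables with scalar coefficients.

\begin{defi}
Let $\TT$ be the compact space of triples $(\mu,\nu,\lambda)$ of probability measures on $[-2,2]$, $[-2,2]$ and $[-8,8]$, metrized by the sum of the Wasserstein distances $W_1$.
\begin{enumerate}
\item[1.] We write $\Ht\subset\TT$ for the set of triples of distributions $(\mu_a,\mu_b,\mu_{i[a,b]})$, where $a,b$ are self-adjoint elements of norm at most $2$ in some tracial von Neumann algebra.
\item[2.] We write $\Hm$ for the closure of the set of such triples coming from Hermitian matrices, of arbitrary size, with the normalized trace.
\item[3.] An \emph{effective inequality} is a condition $\Phi\le0$, where $\Phi:\TT\to\mathbb{R}$ is Lipschitz. It is specified by a rational Lipschitz constant and a program that computes $\Phi$, to any requested accuracy, on finitely supported measures with rational atoms and weights.
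\end{enumerate}
\end{defi}

The bound $2$ is only a normalization. Effective inequalities include rational polynomial inequalities between moments. They also include inequalities between integrals of quantile functions over rational intervals, which is the form that the Horn inequalities take.

\begin{thm}\label{thm.main}
The set $\Hm$ is not the solution set of any recursively enumerable family of effective inequalities.
\end{thm}

\begin{thm}\label{thm.gap}
The inclusion $\Hm\subset\Ht$ is strict. That is, there are self-adjoint $a,b$ in a $\mathrm{II}_1$ factor such that $(\mu_a,\mu_b,\mu_{i[a,b]})$ is not a limit of eigenvalue distributions of triples of Hermitian matrices $(A,B,i[A,B])$.
\end{thm}

Both sets are closed and convex, so the theorems have a dual form. For real polynomials $f,g,h$ in one variable, put
\begin{equation}\label{eq.Omega}
\Omega(f,g,h):=\sup\ \tr\big(f(A)+g(B)+h(i[A,B])\big).
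\end{equation}
The supremum is over Hermitian matrices of all sizes with $\|A\|,\|B\|\le2$.

\begin{cor}\label{cor.trace}
Consider polynomials $f,g,h$ with rational coefficients.
\begin{enumerate}
\item[1.] No algorithm approximates $\Omega(f,g,h)$ to a requested accuracy, and no algorithm decides whether $\Omega(f,g,h)\le0$.
\item[2.] There are $f,g,h$ such that $\tau(f(a)+g(b)+h(i[a,b]))\le0$ holds for all Hermitian matrices of norm at most $2$, but fails for two self-adjoint elements of norm at most $2$ in a $\mathrm{II}_1$ factor.
\end{enumerate}
\end{cor}

\subsection{Rephrasing exact covers in terms of spectra}

The results above come from a reduction which is independent of $\mathrm{MIP}^*=\mathrm{RE}$.

\begin{defi}
An \emph{exact cover system} $\Sigma$ consists of a finite set of variables and a finite nonempty list of nonempty subsets of it, called \emph{constraints}. A \emph{solution} of $\Sigma$ in a tracial algebra is a family of projections $(p_z)$, one for each variable, such that $\sum_{z\in C}p_z=1$ for every constraint $C$.
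\end{defi}

\begin{thm}\label{thm.reduction}
From an exact cover system $\Sigma$ one can compute a rational $s_0>0$ and, for each rational $s\in(0,s_0]$, a finite list of effective inequalities, whose solution sets $\KK_s\subset\TT$ have the following properties.
\begin{enumerate}
\item[1.] Suppose that $\Sigma$ has a solution in $\MM$. Then every $\KK_s$ contains a triple realized in $M_2(\NN)$, where $\NN$ is a corner of a matrix algebra over $\MM$.
\item[2.] Suppose that $s_j\to0$ and that $\KK_{s_j}$ contains a triple realized in $\MM_j$. Then $\Sigma$ has a solution in a corner of an ultraproduct of corners of the $\MM_j$.
\end{enumerate}
\end{thm}

The idea is as follows. Suppose that two operators almost commute, and think of their joint spectrum as a set of points in the plane. To first order, their commutator is a matrix indexed by these points. Its entry at a pair of points must be small when the product of their horizontal and vertical distances is small, and it is otherwise arbitrary. With two length scales there are three ways for the product to be small. This is enough to prescribe the zero pattern of a Gram matrix of projections, and hence to encode $\Sigma$.

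The difficulty is that the two distributions do not determine the joint spectrum. To pin it down, we place the construction inside a small perturbation of two anticommuting Pauli matrices. The perturbation has room for a third operator, which labels the points. A single trace inequality then forces both of the almost commuting operators to respect these labels.

\subsection{Generalization to other polynomials and to unitaries}

For a self-adjoint non-commutative polynomial $P$ and $r>0$, define $\Omega_P(r;f,g,h)$ as in \eqref{eq.Omega}, with $P(A,B)$ in place of $i[A,B]$ and $r$ in place of $2$.

\begin{cor}\label{cor.poly}
Let $P$ have coefficients in $\mathbb{Q}(i)$. Assume that its nonconstant homogeneous part of lowest degree, or the one of highest degree, is a multiple of $i[x,y]$. Then $\Omega_P$ cannot be approximated by an algorithm. Moreover, for some rational $r,f,g,h$ it is strictly smaller than the corresponding supremum over tracial algebras.
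\end{cor}

The conjugacy classes of two unitary matrices and of their product are governed by the inequalities of \cite{AW,Bel}. The group commutator behaves differently.

\begin{cor}\label{cor.unitary}
There are unitaries $u,v$ in a $\mathrm{II}_1$ factor such that $(\mu_u,\mu_v,\mu_{uvu^*v^*})$ is not a limit of the corresponding triples for unitary matrices.
\end{cor}

We do not settle the analogous questions for the anti-commutator $ab+ba$. Remark \ref{rem.anti} explains where the minus sign is used.

The remaining five sections are arranged as follows. Section \ref{sec.prelim} collects the background and two lemmas on $2\times2$ operator matrices. Section \ref{sec.sets} defines the sets $\KK_s$. The two parts of Theorem \ref{thm.reduction} are proved in Sections \ref{sec.complete} and \ref{sec.sound}. The other results are deduced in Section \ref{sec.app}.

\section{Preliminaries}\label{sec.prelim}

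\subsection{Tracial algebras}

A \emph{tracial algebra} is a von Neumann algebra with a faithful normal tracial state $\tau$. Corners and matrix algebras carry their normalized traces, also denoted by $\tau$. Every tracial algebra embeds in a $\mathrm{II}_1$ factor with its trace preserved. We put $\|x\|_p=\tau(|x|^p)^{1/p}$. The symbols $O(r)$, $O_1(r)$ and $O_2(r)$ denote errors bounded by a constant times $r$ in the operator norm, in $\|\cdot\|_1$ and in $\|\cdot\|_2$, respectively. An operator that is both $O(1)$ and $O_1(r)$ is $O_2(\sqrt r)$.

Let $\RR$ be the hyperfinite $\mathrm{II}_1$ factor. A tracial algebra is \emph{embeddable} if its separable subalgebras embed in the ultrapower $\RR^\omega$. This class is closed under corners, matrix amplifications and ultraproducts. A triple lies in $\Hm$ exactly when it is realized in an embeddable algebra; this is the microstates formulation of embeddability, see \cite[Section 3]{CD}. Direct sums and ultraproducts show that $\Hm$ and $\Ht$ are convex and closed.

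A \emph{partition of unity} is a finite family of projections with sum $1$. For two of them, $(E_v)$ and $(F_v)$, and real numbers $t_v$, we have
\begin{equation}\label{eq.transport}
\Big\|\sum_v t_vE_v-\sum_v t_vF_v\Big\|_2^2=\sum_{u,v}(t_u-t_v)^2\,\tau(E_uF_v).
\end{equation}
We also use the following consequence of Weyl's inequality. Let $T,T_0$ be self-adjoint with $\|T-T_0\|\le r$, and let $T_0$ have finite spectrum with gaps larger than $2r$. Then $\mu_T([t-r,t+r])=\mu_{T_0}(\{t\})$ for each eigenvalue $t$ of $T_0$.

\subsection{Games and exact covers}

A nonlocal game consists of finite sets of questions and answers, a rational probability $\pi$ on pairs of questions, and a rule $D(q,q',j,j')\in\{0,1\}$. By \cite[Theorem 3.6]{KPS}, its \emph{synchronous value} is
\[
\sup\ \sum_{q,q'}\pi(q,q')\sum_{j,j'}D(q,q',j,j')\,\tau(p_{q,j}\,p_{q',j'}),
\]
where $(p_{q,j})_j$ is a partition of unity in $\RR$ for each question $q$. We use the main theorem of \cite{MIP} in the form recorded in \cite[Section 3]{GH}.

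\begin{thm}[\cite{MIP}]\label{thm.mip}
There is a computable map from Turing machines to nonlocal games such that the synchronous value is $1$ if the machine halts, and is at most $1/2$ if it does not.
\end{thm}

\begin{cor}\label{cor.mip}
There is a computable map from Turing machines to exact cover systems such that the machine halts if and only if the system has a solution in an embeddable algebra.
\end{cor}

\begin{proof}
Partitions of unity in $\RR^\omega$ lift to sequences of partitions of unity in $\RR$. So the synchronous value is $1$ exactly when there are partitions $(p_{q,j})_j$ in $\RR^\omega$ with $p_{q,j}p_{q',j'}=0$ whenever $\pi(q,q')>0$ and $D(q,q',j,j')=0$. A relation $pp'=0$ between distinct variables is equivalent to $p+p'+y=1$ for a new projection $y$. A relation $pp=0$ is equivalent to the two constraints $p+y=1$ and $y=1$.
\end{proof}

\subsection{Two-by-two operator matrices}

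The first lemma is the classical block diagonalization through a Riccati equation; see \cite{Ste}. We include the proof because we need the estimate in two norms.

\begin{lemma}\label{lem.block}
Let $X=\left(\begin{smallmatrix}X_+&\xi\\ \xi^*&X_-\end{smallmatrix}\right)\in M_2(\NN)$ be self-adjoint, with $\|X\|\le3$, $X_+\ge\frac12$, $X_-\le-\frac12$ and $\|\xi\|\le\frac1{10}$. Then $X$ is unitarily equivalent in $M_2(\NN)$ to an operator $\diag(Y_+,Y_-)$ with
\[
Y_\pm=X_\pm+O(\|\xi\|^2)\qquad\text{and}\qquad Y_\pm=X_\pm+O_1(\|\xi\|_2^2).
\]
The implied constants are absolute.
\end{lemma}

\begin{proof}
The map $K\mapsto KX_+-X_-K$ has the inverse
\[
T\mapsto\int_0^\infty e^{tX_-}Te^{-tX_+}\,dt,
\]
which is contractive for both $\|\cdot\|$ and $\|\cdot\|_2$. By the contraction principle, the equation $KX_+-X_-K=\xi^*-K\xi K$ has a solution with $\|K\|\le2\|\xi\|$. This solution satisfies $\|K\|_2\le(1+\|K\|^2)\|\xi\|_2\le2\|\xi\|_2$. The equation says that the graph of $K$ is invariant under $X$. Therefore the unitary
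\[
U=\begin{pmatrix}1&-K^*\\K&1\end{pmatrix}
\begin{pmatrix}(1+K^*K)^{-1/2}&0\\0&(1+KK^*)^{-1/2}\end{pmatrix}
\]
makes $U^*XU$ diagonal. Its first entry is
\[
Y_+=(1+K^*K)^{-1/2}\big(X_++\xi K+K^*\xi^*+K^*X_-K\big)(1+K^*K)^{-1/2}.
\]
Each term of $Y_+-X_+$ contains two factors from $\{K,K^*,\xi,\xi^*\}$, and its other factors are bounded. H\"older's inequality gives both estimates. The entry $Y_-$ is treated in the same way.
\end{proof}

Let $\sigma_x,\sigma_y,\sigma_z$ be the Pauli matrices, so that $\sigma_z=\diag(1,-1)$ and $\sigma_z\sigma_x=i\sigma_y$. In $M_2(\NN)=\NN\otimes M_2$ we omit the tensor signs.

\begin{lemma}\label{lem.pauli}
Let $M,M',\Delta,\Delta',\theta\in\NN$ be self-adjoint, and put
\begin{equation}\label{eq.form}
a=M+\Delta\sigma_z,\qquad b=M'+\Delta'\sigma_x+\theta\sigma_z.
\end{equation}
In an orthonormal eigenbasis of $\sigma_y$ one has
\[
i[a,b]=\begin{pmatrix}\Gamma+J&\xi\\ \xi^*&\Gamma-J\end{pmatrix},
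\qquad
\begin{aligned}
\Gamma&=i[M,M']+i[\Delta,\theta],\\
J&=\Delta\Delta'+\Delta'\Delta.
\end{aligned}
\]
Here $\xi$ is a linear combination of $[M,\Delta']$, $[M,\theta]$ and $[\Delta,M']$ with coefficients of modulus one.
\end{lemma}

\begin{proof}
Expanding the commutator gives
\[
i[a,b]=\Gamma-J\sigma_y+i[M,\Delta']\sigma_x+\big(i[M,\theta]+i[\Delta,M']\big)\sigma_z .
\]
In a basis where $-\sigma_y=\diag(1,-1)$, the matrices $\sigma_x$ and $\sigma_z$ are off-diagonal, with entries of modulus one.
\end{proof}

\section{The sets \texorpdfstring{$\KK_s$}{Ks}}\label{sec.sets}

In this section we first replace $\Sigma$ by an equivalent system that can be drawn in the plane. We then turn the drawing into conditions on three measures. The first step is a variant of the usual copying of variables in satisfiability problems.

\subsection{Rows, columns and cells}

Discard the variables that lie in no constraint, and list each constraint twice. An \emph{occurrence} is a pair $o=(z,C)$, where $C$ is an entry of the list and $z\in C$. Order the occurrences of each variable cyclically, and let $o^+\ne o$ be the successor of $o$. Identify the occurrences and the entries of the list with the first positive integers, all distinct.

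For each occurrence $o=(z,C)$ introduce four \emph{points} $o_1,o_2,o_3,o_4$, with the following labels.
\[
\begin{array}{c|cc|cc}
v&\alpha(v)&\alpha'(v)&\beta(v)&\beta'(v)\\ \hline
o_1&o&0&o&0\\
o_2&o&0&o^+&0\\
o_3&o&1&o&1\\
o_4&o&1&C&0
\end{array}
\]
Let $n\ge8$ be the number of points, and number the points $1,\dots,n$. All labels are at most $n$.

\begin{defi}
The following sets of points are called \emph{lines}.
\begin{enumerate}
\item[1.] The \emph{rows} $\{o_1,o_2\}$ and $\{o_3,o_4\}$.
\item[2.] The \emph{columns} $\{o_2,(o^+)_1\}$ and, for each $C$, $\{(z,C)_4:z\in C\}$.
\item[3.] The \emph{cells} $\{o_1,o_3\}$.
\end{enumerate}
The rows partition the points, and we denote their number by $R=n/2$.
\end{defi}

Rows, columns and cells are level sets of $(\alpha,\alpha')$, $(\beta,\beta')$ and $(\alpha,\beta)$, respectively. All other nonempty level sets of these three maps are singletons. Hence:
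\begin{equation}\label{eq.lines}
\begin{gathered}
\text{two distinct points lie on a common line if and only if}\\
\text{they have the same }(\alpha,\alpha'),\ (\beta,\beta')\text{ or }(\alpha,\beta).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem.layout}
The system $\Sigma$ has a solution in $\MM$ if and only if there are projections $e_1,\dots,e_n\in\MM$ with $\sum_{v\in L}e_v=1$ for every line $L$.
\end{lemma}

\begin{proof}
The rows and cells say that $e_{o_2}=e_{o_3}=1-e_{o_1}$ and $e_{o_4}=e_{o_1}$. The columns of the first kind then say that $e_{o_1}$ depends only on the variable of $o$. The remaining columns are the constraints of $\Sigma$.
\end{proof}

\subsection{The spectral conditions}

\begin{nota}
Let $s_0=n^{-C_0}$, where $C_0$ is a sufficiently large absolute integer, fixed in Section \ref{sec.complete}. For $0<s\le s_0$ put
\[
\eta=s^6,\qquad\kappa=s^{20},\qquad\eps=s^{50},
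\]
and for each point $v$ put
\[
x_v=\alpha(v)+s^4\alpha'(v)+s^8v,\qquad
y_v=\beta(v)+s^4\beta'(v)+s^8v,\qquad
d_v=\kappa v .
\]
Distinct points satisfy $|x_u-x_v|\ge s^8$ and $|y_u-y_v|\ge s^8$.
\end{nota}

\begin{defi}
A triple $(\mu,\nu,\lambda)\in\TT$ belongs to $\KK_s$ if there are weights $w_v\ge0$, with $\sum_{v\in L}w_v=1/R$ for every line $L$, such that the following hold.
\begin{enumerate}
\item[(K1)] For each $v$, the measure $\mu$ gives mass $w_v/2$ to each of the two closed intervals of radius $\eps\kappa s$ centered at
\[
1+\eps(x_v+d_v)\qquad\text{and}\qquad-1+\eps(x_v-d_v).
\]
The same holds for $\nu$, with the centers
\[
1+\eps(y_v-d_v)\qquad\text{and}\qquad-1+\eps(y_v+d_v).
\]
\item[(K2)] The measure $\lambda$ gives the masses $\frac12$, $\frac{R-1}{2R}$ and $\frac1{2R}$ to the closed intervals of radius $\eps^2\eta s$ centered at
\[
-2,\qquad 2-2\eps^2\eta\qquad\text{and}\qquad 2+2\eps^2\eta(R-1),
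\]
respectively.
\item[(K3)] One has
\[
\int|t|\,d\mu+\int|t|\,d\nu-\frac12\int|t|\,d\lambda-1\ \le\ \eps^2\Big(\sum_vw_vd_v^2+\kappa^2s\Big).
\]
\end{enumerate}
\end{defi}

The weights have sum $1$, because the rows partition the points. So each measure is supported on its list of intervals, and these intervals are disjoint. The support conditions say that the integral of the distance to the union of the intervals is at most $0$. Given these, the mass of each interval, and hence each $w_v$, is the integral of a piecewise linear function. Thus, for rational $s$, the set $\KK_s$ is defined by finitely many effective inequalities, computable from $\Sigma$ and $s$.

\section{From a solution to a commutator}\label{sec.complete}

Here we prove the first part of Theorem \ref{thm.reduction}. In this section every implied constant is at most an absolute power of $n$. Indeed, only sums over points or pairs of points occur, together with products of boundedly many operators of norm at most a fixed power of $n$. We take $C_0$ so large that each of these constants is at most $1/s_0$.

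The starting point is the description of orthogonality by zeros of a Gram matrix, familiar from orthogonal representations of graphs \cite{Lov}.

\begin{proof}[Proof of Theorem \ref{thm.reduction}, part 1]
Take projections $e_v\in\MM$ as in Lemma \ref{lem.layout}. Summing over the rows gives $\sum_ve_v=R\cdot1$. Let
\[
e=\diag(e_1,\dots,e_n),\qquad\NN=eM_n(\MM)e,
\]
and let $E_v\in\NN$ be the $v$-th diagonal summand of $e$. The numbers $w_v:=\tau(E_v)=\tau(e_v)/R$ add up to $1/R$ along each line.

The matrix $G=(e_ue_v)_{u,v}\in\NN$ satisfies $G^2=RG$ and $\tau(G)=1$. So $G$ is $R$ times a projection of trace $1/R$. The block $D_{uv}:=E_u(G-1)E_v$ vanishes if $u=v$, and also if $u$ and $v$ lie on a common line.

\smallskip
\noindent\textbf{Step 1: two almost commuting operators.}
By \eqref{eq.lines}, a pair $u\ne v$ on no common line is of one of the following two types.
\begin{enumerate}
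\item[I.] $\beta(u)\ne\beta(v)$. Then $|y_u-y_v|\ge\frac12$ and $|x_u-x_v|\ge\frac12s^4$.
\item[II.] $\beta(u)=\beta(v)$. Then $|x_u-x_v|\ge\frac12$ and $|y_u-y_v|\ge\frac12s^4$.
\end{enumerate}
Put $X=\sum x_vE_v$, $Y=\sum y_vE_v$ and $d=\sum d_vE_v$. Summing over ordered pairs of each type, define the self-adjoint operators
\[
H=-\sum_{\mathrm{I}}\frac{\eta D_{uv}}{(x_u-x_v)(y_u-y_v)},\qquad
H'=\sum_{\mathrm{II}}\frac{\eta D_{uv}}{(x_u-x_v)(y_u-y_v)}.
\]
Then $H$ and $H'$ are $O(s^2)$, while $[H,X]$ and $[H',Y]$ are $O(\eta)$. Therefore
\begin{align*}
m&:=e^{iH}Xe^{-iH}=X+i[H,X]+O(\eta s^2),\\
m'&:=e^{iH'}Ye^{-iH'}=Y+i[H',Y]+O(\eta s^2).
\end{align*}
The operator $-[[H,X],Y]$ is the sum of the $\eta D_{uv}$ of type I, and $-[X,[H',Y]]$ is the sum of those of type II. Since $[X,Y]=0$, we get
\begin{equation}\label{eq.Q}
Q:=i[m,m']=\eta(G-1)+O(\eta s^2).
\end{equation}
Since $d=O(\kappa)$, we also have
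\begin{equation}\label{eq.legs}
\begin{aligned}
m\pm d&=e^{iH}(X\pm d)e^{-iH}+O(\kappa s^2),\\
m'\pm d&=e^{iH'}(Y\pm d)e^{-iH'}+O(\kappa s^2).
\end{aligned}
\end{equation}

\smallskip
\noindent\textbf{Step 2: a perturbation of the Pauli matrices.}
Define $a,b\in M_2(\NN)$ by \eqref{eq.form}, with $\theta=0$ and
\[
M=\eps m,\quad M'=\eps m',\quad\Delta=1+\eps d,\quad\Delta'=1-\eps d+\eps^2\big(d^2+\tfrac12Q\big).
\]
Then $a=\diag(M+\Delta,M-\Delta)$, and $b$ is unitarily equivalent to $\diag(M'+\Delta',M'-\Delta')$. So (K1) follows from \eqref{eq.legs}.

In Lemma \ref{lem.pauli} we have
\[
\Gamma=\eps^2Q,\qquad J=2+\eps^2Q+O(\eps^3),\qquad\xi=O(\eps^2).
\]
By Lemma \ref{lem.block}, the commutator $c=i[a,b]$ is unitarily equivalent to
\[
\diag(\Gamma+J,\Gamma-J)+O(\eps^4)=\diag(2+2\eps^2Q,\,-2)+O(\eps^3).
\]
Together with \eqref{eq.Q}, this gives (K2).

Finally, $\tau|a|=\tau(\Delta)$, $\tau|b|=\tau(\Delta')$ and $\tau|c|=2\tau(\Delta\Delta')+O(\eps^4)$. Hence the left side of (K3) equals
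\[
-\tau\big((\Delta-1)(\Delta'-1)\big)+O(\eps^4)=\eps^2\sum_vw_vd_v^2+O(\eps^3).
\]
Since $\eps=\kappa^2s^{10}$, condition (K3) holds.
\end{proof}

\section{Detailed study of the pairs that realize \texorpdfstring{$\KK_s$}{Ks}}\label{sec.sound}

We now show that every pair whose triple lies in $\KK_s$ has approximately the structure built in Section \ref{sec.complete}. The system $\Sigma$ is fixed and $s$ is small. Implied constants may depend on $\Sigma$, but not on $s$, on the algebra or on the pair.

Let $a,b\in\MM$ be self-adjoint and put $c=i[a,b]$. Assume that $(\mu_a,\mu_b,\mu_c)\in\KK_s$, with weights $w_v$.

\subsection{Removing the Pauli matrices}

\begin{prop}\label{prop.pauli}
There is a corner $\NN$ of $\MM$ containing self-adjoint operators $m,m',d$ of norm $O(1)$, a projection $\Pi$ of trace $1/R$, and partitions of unity $(E_v^\pm)$ and $(F_v^\pm)$ with $\tau(E_v^\pm)=\tau(F_v^\pm)=w_v$, such that
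\begin{align}
m\pm d&=\sum_v(x_v\pm d_v)E_v^\pm+O_2(\kappa s),\label{eq.A}\\
m'\mp d&=\sum_v(y_v\mp d_v)F_v^\pm+O_2(\kappa s),\label{eq.B}\\
\tau(d^2)&\le\sum_vw_vd_v^2+O(\kappa^2s),\label{eq.budget}\\
i[m,m']&=\eta(R\Pi-1)+O_1(\eta s).\label{eq.C}
\end{align}
\end{prop}

\begin{proof}
\textbf{Step 1: normal form.}
Let $P$ be the spectral projection of $a$ for $(0,\infty)$, and put $S=2P-1$. By (K1) and (K2),
\[
a=S+O(\eps),\qquad b^2=1+O(\eps),\qquad c^2=4+O(\eps).
\]
Write $b=(b_{jk})$ with respect to $P$ and $1-P$. Squaring $i[S,b]=c+O(\eps)$ gives
\[
b_{12}b_{12}^*=P+O(\eps),\qquad b_{12}^*b_{12}=1-P+O(\eps).
\]
So the polar part of $b_{12}$ is an equivalence between $1-P$ and $P$. It identifies $\MM$ with $M_2(\NN)$, where $\NN=P\MM P$, in such a way that $b_{12}$ becomes a positive operator $\Delta'=1+O(\eps)$.

The pair $a,b$ now has the form \eqref{eq.form}, with $M=O(\eps)$, $\Delta=1+O(\eps)$ and
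\[
M'=\tfrac12(b_{11}+b_{22}),\qquad\theta=\tfrac12(b_{11}-b_{22}).
\]
The diagonal entries of $b^2=1+O(\eps)$ show that $b_{11}$ and $b_{22}$ are $O(\sqrt\eps)$. The off-diagonal entry shows that $b_{11}+b_{22}=O(\eps)$. Thus $\theta=O(\sqrt\eps)$, and we may write
\[
M=\eps m,\qquad M'=\eps m',\qquad\Delta=1+\eps d,\qquad\Delta'=1+\eps d',
\]
with $m,m',d,d'$ of norm $O(1)$. The diagonal entries of $a$ are $\pm1+\eps(m\pm d)$, so (K1) gives \eqref{eq.A}.

\smallskip
\noindent\textbf{Step 2: the two halves of the commutator.}
In Lemma \ref{lem.pauli}, the operators $\xi$ and $\Gamma$ are $O(\eps^{3/2})$, and $J=2+O(\eps)$. By Lemma \ref{lem.block}, $c$ is unitarily equivalent to $\diag(Y_+,Y_-)$, where
\[
Y_\pm=\Gamma\pm J+O(\eps^3).
\]
In particular $Y_+>0>Y_-$. By (K2), there is a spectral projection $\Pi$ of $Y_+$, of trace $1/R$, such that
\[
Y_+=2+2\eps^2\eta(R\Pi-1)+O(\eps^2\eta s),\qquad Y_-=-2+O(\eps^2\eta s).
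\]
Adding the two relations gives
\begin{equation}\label{eq.Gamma}
\Gamma=\eps^2\eta(R\Pi-1)+O(\eps^2\eta s).
\end{equation}
Subtracting them gives $J=2+O(\eps^2)$. Since $J=2+2\eps(d+d')+O(\eps^2)$, we obtain
\begin{equation}\label{eq.dd}
d'=-d+O(\eps).
\end{equation}
We also record that $\tau|c|=\frac12\tau(Y_+-Y_-)=2\tau(\Delta\Delta')+O(\eps^3)$.

\smallskip
\noindent\textbf{Step 3: the trace inequality.}
The operator $W=(\sigma_x+\theta\sigma_z)(1+\theta^2)^{-1/2}$ is a self-adjoint unitary. Hence, for small $s$,
\begin{align*}
\tau|b|&\ge\tau(bW)=\tau\big((\Delta'+\theta^2)(1+\theta^2)^{-1/2}\big)\\
&\ge\tau(\Delta')+\Big(1-\tfrac12\|\Delta'\|-\tfrac12\|\theta\|^2\Big)\tau(\theta^2)
\ \ge\ \tau(\Delta')+\tfrac14\tau(\theta^2).
\end{align*}
Also $\tau|a|=\tau(\Delta)$. So the left side of (K3) is at least
\[
-\eps^2\tau(dd')+\tfrac14\tau(\theta^2)-O(\eps^3)
=\eps^2\tau(d^2)+\tfrac14\tau(\theta^2)-O(\eps^3),
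\]
where we used \eqref{eq.dd}. Comparing with the right side of (K3) gives \eqref{eq.budget}, as well as
\[
\|d\|_2=O(\kappa),\qquad\|\theta\|_2=O(\eps\kappa).
\]
Consequently $[\Delta,\theta]=\eps[d,\theta]=O_1(\eps^2\kappa^2)$. Now \eqref{eq.C} follows from \eqref{eq.Gamma} and the definition of $\Gamma$.

\smallskip
\noindent\textbf{Step 4: the two halves of $b$.}
In an eigenbasis of $\sigma_x$, the operator $b$ has diagonal entries $M'\pm\Delta'$ and off-diagonal entry $\theta$. By Lemma \ref{lem.block} and \eqref{eq.dd}, it is unitarily equivalent to $\diag(Z_+,Z_-)$, where
\[
\eps^{-1}(Z_\pm\mp1)=m'\mp d+O_1(\eps).
\]
The error in this relation is also $O(1)$, so it is $O_2(\sqrt\eps)$, and $\sqrt\eps\le\kappa s$. Let $F_v^\pm$ be the spectral projections of $Z_\pm$ for the intervals in (K1). Then \eqref{eq.B} holds.
\end{proof}

\subsection{Recovering the joint spectrum}

The next step is a stable form of the equality case in the rearrangement inequality. It shows that $m$ and $m'$ have almost the same spectral projections, matched according to the labels $d_v$.

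\begin{prop}\label{prop.joint}
Put $E_v=E_v^+$, $F_v=F_v^+$, $X=\sum x_vE_v$ and $Y=\sum y_vF_v$. Then
\[
E_v-F_v=O_2(\sqrt s)\qquad\text{and}\qquad i[X,Y]=\eta(R\Pi-1)+O_1(\eta s).
\]
\end{prop}

\begin{proof}
Write $X^\pm=\sum x_vE_v^\pm$ and $D^\pm=\sum d_vE_v^\pm$. By \eqref{eq.A},
\begin{equation}\label{eq.2d}
2d=(X^+-X^-)+D^++D^-+O_2(\kappa s).
\end{equation}
Since $d=O_2(\kappa)$, we have $X^+-X^-=O_2(\kappa)$. The $x_v$ are $s^8$-separated, so \eqref{eq.transport} gives
\[
\sum_{u\ne v}\tau(E_u^+E_v^-)=O(\kappa^2s^{-16})=O(s^{24}).
\]
It follows that $D^+-D^-=O_2(\kappa s^{12})$, and that
\[
\tau\big(D^+(X^+-X^-)\big)=\sum_{u,v}d_u(x_u-x_v)\,\tau(E_u^+E_v^-)=O(\kappa s^{24})=O(\kappa^2s^4).
\]
Taking squared $2$-norms in \eqref{eq.2d}, we find
\[
4\tau(d^2)=\|X^+-X^-\|_2^2+4\sum_vw_vd_v^2+O(\kappa^2s).
\]
By \eqref{eq.budget}, this forces $X^+-X^-=O_2(\kappa\sqrt s)$. Returning to \eqref{eq.2d} and \eqref{eq.A}, we obtain
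\[
d=\sum_vd_vE_v+O_2(\kappa\sqrt s),\qquad m=X+O_2(\kappa).
\]
The same argument applies to \eqref{eq.B}, with $m',-d,y_v,-d_v$ in place of $m,d,x_v,d_v$. It gives
\[
d=\sum_vd_vF_v+O_2(\kappa\sqrt s),\qquad m'=Y+O_2(\kappa).
\]
Compare the two expressions for $d$. The $d_v$ are $\kappa$-separated, so \eqref{eq.transport} gives $\sum_{u\ne v}\tau(E_uF_v)=O(s)$. This implies the first assertion. The second follows from \eqref{eq.C}, because $[X,Y]=[m,m']+O_1(\kappa)$ and $\kappa\le\eta s$.
\end{proof}

\subsection{Recovering the solution}

For a line $L$, put $E_L=\sum_{v\in L}E_v$ and $F_L=\sum_{v\in L}F_v$.

\begin{prop}\label{prop.lines}
For every line $L$, one has $E_L(R\Pi-1)E_L=O_1(\sqrt s)$.
\end{prop}

\begin{proof}
By Proposition \ref{prop.joint}, it is enough to find a contraction $T$ such that
\[
T=E_L+O_2(\sqrt s)\qquad\text{and}\qquad T^*[X,Y]T=O_1(\eta s).
\]

Suppose that $L$ is a row, and take $T=E_L$. For $v\in L$ we have $(X-x_v)E_L=O(s^8)$. Hence
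\[
E_L[X,Y]E_L=\big[(X-x_v)E_L,\,E_LYE_L\big]=O(s^8)=O(\eta s^2).
\]
If $L$ is a column, take $T=F_L$ and exchange the roles of $X$ and $Y$.

Suppose that $L$ is a cell, and let $j$ and $k$ be the values of $\alpha$ and $\beta$ on it. Put
\[
E=\sum_{\alpha(v)=j}E_v,\qquad F=\sum_{\beta(v)=k}F_v,\qquad T=EF.
\]
Since $L=\{v:\alpha(v)=j,\ \beta(v)=k\}$, we have $T=E_L+O_2(\sqrt s)$.

Fix a smooth function $\phi$ equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac12,\frac12)$. With $X'=X-j$ and $Y'=Y-k$, we have $E=\phi(X')$ and $F=\phi(Y')$. For self-adjoint $Z$ and bounded $Z'$, one has $\|[e^{itZ},Z']\|_1\le|t|\,\|[Z,Z']\|_1$. Applying this twice, together with Fourier inversion, gives
\[
\|[E,F]\|_1=O(\|[X,Y]\|_1)=O(\eta).
\]
The operators $EX'$ and $Y'F$ are $O(s^4)$. Therefore
\[
T^*X'Y'T=F(EX')(Y'F)E+F(EX')Y'[E,F]=O_1(s^8+s^4\eta).
\]
Subtracting the adjoint gives $T^*[X,Y]T=O_1(\eta s^2)$.
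\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.reduction}, part 2]
Apply Propositions \ref{prop.pauli}--\ref{prop.lines} for each large $j$, and pass to an ultraproduct $\NN$ of the resulting corners. We obtain a partition of unity $(E_v)$ and a projection $\Pi$ such that, for every line $L$,
\[
\tau(E_L)=\tau(\Pi)=1/R,\qquad R\,E_L\Pi E_L=E_L .
\]
So $V_L=\sqrt R\,\Pi E_L$ is a partial isometry with initial projection $E_L$. Its final projection lies under $\Pi$ and has the same trace, so it equals $\Pi$.

Put $e_v=R\,\Pi E_v\Pi$. For any line $L$ through $v$, we have $e_v=V_LE_vV_L^*$. Hence $e_v$ is a projection, and $\sum_{v\in L}e_v=\Pi$. By Lemma \ref{lem.layout}, the system $\Sigma$ has a solution in $\Pi\NN\Pi$.
\end{proof}

\section{Applications}\label{sec.app}

We first prove the statements about the commutator. We then transfer them to other expressions by scaling.

\subsection{Undecidability and failure of matrix approximation}

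\begin{proof}[Proof of Theorem \ref{thm.main}]
Suppose that $\Hm$ is the solution set of a recursively enumerable family $\Phi_1\le0,\Phi_2\le0,\dots$ of effective inequalities. Given a Turing machine, compute the system $\Sigma$ of Corollary \ref{cor.mip} and the corresponding sets $\KK_s$.

If the machine halts, then $\Sigma$ has a solution in an embeddable algebra. By part 1 of Theorem \ref{thm.reduction}, $\KK_s$ meets $\Hm$ for every rational $s\le s_0$. Conversely, if $\KK_s$ meets $\Hm$ for every such $s$, then part 2 gives a solution in an embeddable algebra, so the machine halts. Thus the machine fails to halt exactly when $\KK_s\cap\Hm=\emptyset$ for some rational $s\in(0,s_0]$.

Let $\Psi_s$ be the maximum of the finitely many functions defining $\KK_s$. By compactness of $\TT$, the intersection $\KK_s\cap\Hm$ is empty exactly when, for some $l$,
\[
\min_{\TT}\ \max(\Psi_s,\Phi_1,\dots,\Phi_l)>0 .
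\]
This minimum can be computed to any accuracy by evaluating the functions on a finite net of rational triples. Searching over $s$, $l$ and the accuracy would therefore enumerate the machines that do not halt, which is impossible.
\end{proof}

For polynomials $f,g,h$ with rational coefficients, consider the effective inequality
\begin{equation}\label{eq.linear}
\int f\,d\mu+\int g\,d\nu+\int h\,d\lambda\le0 .
\end{equation}
We will use the following consequence of the Hahn--Banach and Weierstrass theorems. If $\mathcal{C}\subset\TT$ is nonempty, closed and convex, then each triple outside $\mathcal{C}$ violates some inequality \eqref{eq.linear} that holds strictly on $\mathcal{C}$.

\begin{proof}[Proof of Theorem \ref{thm.gap}]
By Theorem \ref{thm.main}, it is enough to describe $\Ht$ by a recursively enumerable family of effective inequalities. This is a standard consequence of the tracial moment relaxations; compare \cite{KS}. We recall the argument.

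Fix $f,g,h$ and let $k$ be large. Consider the unital Hermitian linear functionals $\ell$ on the polynomials of degree at most $2k$ in two self-adjoint non-commuting variables $x,y$. Require that $\ell$ vanish on commutators and be nonnegative on $w^*w$, $w^*(4-x^2)w$ and $w^*(4-y^2)w$, whenever the degrees allow. Let $\Omega_k$ be the supremum of $\ell(f(x)+g(y)+h(i[x,y]))$ over these functionals.

The value of $\ell$ on a word of length $j$ is bounded by $2^j$ in modulus. By a diagonal argument and the GNS construction, $\Omega_k$ decreases to the supremum of the left side of \eqref{eq.linear} over $\Ht$. Whether $\Omega_k\le0$ can be decided by Tarski's algorithm. So the inequalities \eqref{eq.linear} with $\Omega_k\le0$ for some $k$ form a recursively enumerable family. They all hold on $\Ht$, and they include every inequality \eqref{eq.linear} that holds strictly on $\Ht$. Hence their solution set is $\Ht$.
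\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.trace}]
Either algorithm in part 1 would enumerate a family of inequalities \eqref{eq.linear} that hold on $\Hm$ and that includes all those with $\Omega(f,g,h)<0$. The solution set of this family would be $\Hm$, contradicting Theorem \ref{thm.main}. For part 2, separate a point of $\Ht\setminus\Hm$ from $\Hm$ by an inequality \eqref{eq.linear}.
\end{proof}

\subsection{Other polynomials and group commutators}

\begin{proof}[Proof of Corollary \ref{cor.poly}]
Let $\gamma\, i[x,y]$, with $\gamma\in\mathbb{Q}\setminus\{0\}$, be the homogeneous part in question. Uniformly for $\|a\|,\|b\|\le2$ in any tracial algebra,
\[
\frac{P(\delta a,\delta b)-P(0,0)}{\gamma\delta^2}\longrightarrow i[a,b]
\]
in norm and at a computable rate. Here $\delta\to0$ in the case of lowest degree, and $\delta\to\infty$ in the case of highest degree. Hence
\[
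\Omega_P\Big(2\delta;\ f\big(\tfrac{\cdot}{\delta}\big),\ g\big(\tfrac{\cdot}{\delta}\big),\ h\big(\tfrac{\cdot\,-P(0,0)}{\gamma\delta^2}\big)\Big)\longrightarrow\Omega(f,g,h)
\]
at a computable rate. The same limit holds for the suprema over tracial algebras. Both assertions now follow from Corollary \ref{cor.trace}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.unitary}]
Take $a,b$ as in Theorem \ref{thm.gap}, with norms at most $2$. For $0<\delta<1$ put $u=e^{i\delta a}$ and $v=e^{i\delta b}$. Suppose that the conclusion fails for every $\delta$. Then there are unitaries $u',v'$ in an embeddable algebra with the same triple of distributions as $u,v$.

Write $u'=e^{i\delta a'}$ and $v'=e^{i\delta b'}$, where $a'$ and $b'$ have the distributions of $a$ and $b$. Expanding the exponentials gives
\[
\delta^{-2}\operatorname{Im}(uvu^*v^*)=i[a,b]+O(\delta),
\]
and the same holds for the primed pair. So the distributions of $i[a,b]$ and $i[a',b']$ are within $O(\delta)$ of each other. Letting $\delta\to0$ places $(\mu_a,\mu_b,\mu_{i[a,b]})$ in the closed set $\Hm$, a contradiction.
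\end{proof}

\begin{rem}\label{rem.anti}
The proof rests on a cancellation in Lemma \ref{lem.pauli}. The leading term $J$ enters the two halves of $i[a,b]$ with opposite signs, so their average isolates the small commutator $i[M,M']$. For $ab+ba$ at the same Pauli matrices the two halves coalesce, and the angle $\theta$ enters at first order, so we cannot separate it from the data to be encoded. Whether Theorems \ref{thm.main} and \ref{thm.gap} hold for the anti-commutator remains open.
\end{rem}

\begin{thebibliography}{BCDLT}

\bibitem[AW]{AW} S.~Agnihotri and C.~Woodward, \emph{Eigenvalues of products of unitary matrices and quantum Schubert calculus}, Math. Res. Lett. 5 (1998).

\bibitem[Bel]{Bel} P.~Belkale, \emph{Local systems on $\mathbb{P}^1-S$ for $S$ a finite set}, Compositio Math. 129 (2001).

\bibitem[BCDLT]{BCDLT} H.~Bercovici, B.~Collins, K.~Dykema, W.~S. Li and D.~Timotin, \emph{Intersections of Schubert varieties and eigenvalue inequalities in an arbitrary finite factor}, J. Funct. Anal. 258 (2010).

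\bibitem[BL]{BL} H.~Bercovici and W.~S. Li, \emph{Eigenvalue inequalities in an embeddable factor}, Proc. Amer. Math. Soc. 134 (2006).

\bibitem[CD]{CD} B.~Collins and K.~Dykema, \emph{A linearization of Connes' embedding problem}, New York J. Math. 14 (2008).

\bibitem[FMNS]{FMNS} M.~Fevrier, M.~Mastnak, A.~Nica and K.~Szpojankowski, \emph{Using Boolean cumulants to study multiplication and anti-commutators of free random variables}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem[FFLP]{FFLP} S.~Fomin, W.~Fulton, C.-K. Li and Y.-T. Poon, \emph{Eigenvalues, singular values, and Littlewood--Richardson coefficients}, Amer. J. Math. 127 (2005).

\bibitem[GH]{GH} I.~Goldbring and B.~Hart, \emph{The universal theory of the hyperfinite $\mathrm{II}_1$ factor is not computable}, arXiv:2006.05629.

\bibitem[Hor]{Horn} A.~Horn, \emph{Eigenvalues of sums of Hermitian matrices}, Pacific J. Math. 12 (1962).

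\bibitem[JNVWY]{MIP} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright and H.~Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem[JM]{JM} S.~G.~G. Johnston and C.~McSwiggen, \emph{On the limiting Horn inequalities}, arXiv:2410.08907.

\bibitem[KPS]{KPS} S.-J. Kim, V.~Paulsen and C.~Schafhauser, \emph{A synchronous game for binary constraint systems}, J. Math. Phys. 59 (2018).

\bibitem[KS]{KS} I.~Klep and M.~Schweighofer, \emph{Connes' embedding conjecture and sums of hermitian squares}, Adv. Math. 217 (2008).

\bibitem[Kly]{Kly} A.~Klyachko, \emph{Stable bundles, representation theory and Hermitian operators}, Selecta Math. 4 (1998).

\bibitem[KT]{KT} A.~Knutson and T.~Tao, \emph{The honeycomb model of $GL_n(\mathbb{C})$ tensor products I}, J. Amer. Math. Soc. 12 (1999).

\bibitem[Lov]{Lov} L.~Lov\'asz, \emph{On the Shannon capacity of a graph}, IEEE Trans. Inform. Theory 25 (1979).

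\bibitem[MStZ]{MSZ} P.~Massey, D.~Stojanoff and S.~Z\'arate, \emph{The spectral spread of Hermitian matrices}, arXiv:2012.08471.

\bibitem[MSlZ]{MSZh} A.~Mehta, W.~Slofstra and Y.~Zhao, \emph{Positivity is undecidable in tensor products of free algebras}, arXiv:2312.05617.

\bibitem[NS]{NS} A.~Nica and R.~Speicher, \emph{Commutators of free random variables}, Duke Math. J. 92 (1998).

\bibitem[Per]{Per} D.~Perales, \emph{On the anti-commutator of two free random variables}, arXiv:2101.09444.

\bibitem[Ste]{Ste} G.~W. Stewart, \emph{Error and perturbation bounds for subspaces associated with certain eigenvalue problems}, SIAM Rev. 15 (1973).

\bibitem[ZS]{ZS} P.~Habib Zadeh and S.~Sra, \emph{Introducing discrepancy values of matrices with application to bounding norms of commutators}, arXiv:2111.11855.

\end{thebibliography}

\end{document}
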